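\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\sO}{\mathcal{O}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fJ}{\mathfrak{J}}
\newcommand{\simq}{\sim_{\bQ}}
\newcommand{\red}{\mathrm{red}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\Bs}{Bs}
\DeclareMathOperator{\Spec}{Spec}

\begin{document}

\title[Boundedness of Fano varieties in characteristic $p$]{On the boundedness of Fano varieties and Mori fiber spaces in characteristic $p>0$}
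\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that $\bQ$-factorial klt Fano varieties of Picard number one with given dimension and Cartier index are bounded in every positive characteristic. More generally, we bound the scheme-theoretic general fibers of klt Mori fiber spaces of given dimension and index. Neither resolution of singularities nor $F$-regularity is assumed. For arbitrary Picard number we prove Batyrev's conjecture in dimension at most $4$, and show that in dimension $n$ it follows from log resolution in dimension at most $n-1$ over imperfect fields.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Batyrev conjectured that klt Fano varieties of given dimension and Cartier index form a bounded family. In characteristic zero the smooth case is due to Koll\'ar, Miyaoka and Mori \cite{KMM92}, and the general case to Hacon, M\textsuperscript{c}Kernan and Xu \cite{HMX14}. Birkar \cite{Bir21} then bounded all $\epsilon$-lc Fano varieties of given dimension. In the singular case the proofs rely on resolution of singularities, vanishing theorems and the log minimal model program (LMMP).

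In characteristic $p>0$ boundedness is known for surfaces \cite{Ale94}. For threefolds there are results under restrictions on $p$ or on the variety \cite{Das21,Sat24,Jia26}. In arbitrary dimension, Luo \cite{Luo26} has bounded the globally $F$-regular Fano varieties whose $F$-signature stays away from zero.

The LMMP also requires boundedness over imperfect fields. The general fiber of a Mori fiber space can be non-normal or non-reduced, and only the generic fiber is klt. Das and Waldron \cite{DW} developed the threefold LMMP over imperfect fields for this reason, and they identified boundedness of geometrically non-reduced del Pezzo surfaces as an ingredient they lacked. See \cite{BM24,BD26} for later work on surfaces over such fields.

In this article we work in arbitrary dimension over an algebraically closed field $k$ of any characteristic $p>0$. We begin with the Fano varieties on which the LMMP is expected to end.

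\begin{theorem}\label{thm:rankone}
Fix $n$, $r$ and $p$. The $n$-dimensional $\bQ$-factorial klt Fano varieties $X$ of Picard number one in characteristic $p$ with $rK_X$ Cartier form a bounded family.
\end{theorem}

This is the case $S=\Spec k$, $B=0$ of the next result.

\begin{theorem}\label{thm:mfs}
Fix $n$, $r$ and $p$. Let $(X,B)$ be a projective $\bQ$-factorial klt pair of dimension $n$ with $r(K_X+B)$ Cartier. Let $g:X\to S$ be a projective contraction such that $\dim S<n$, $\rho(X/S)=1$ and $-(K_X+B)$ is $g$-ample. Then the generic fiber of $g$, polarized by $-r(K_X+B)$, belongs to a bounded class depending only on $n$, $r$ and $p$. So do the scheme-theoretic general fibers of $g$.
\end{theorem}

For higher Picard number we need to resolve the singularities of a generic fiber of smaller dimension.

\begin{theorem}\label{thm:batyrev}
Fix $n$, $r$ and $p$. Assume that $n\leq4$, or that log resolutions exist in dimension at most $n-1$ over $F$-finite fields of characteristic $p$. Then the projective klt pairs $(X,B)$ of dimension $n$ with $-r(K_X+B)$ ample and Cartier form a bounded family.
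\end{theorem}

\begin{remark}
Thus Batyrev's conjecture remains conditional when $n\geq5$ and the Picard number is arbitrary. We do not prove the $\epsilon$-lc form of boundedness. Our constants may depend on $p$ and are not explicit.
\end{remark}

We record two applications.

\begin{corollary}\label{cor:wild}
In Theorem \ref{thm:mfs}, the multiplicity of a general fiber $G$ and the numbers $h^i(G,\sO_G)$ are bounded in terms of $n$, $r$ and $p$.
\end{corollary}

\begin{corollary}\label{cor:finite}
Fix $r$ and a finite field $\mathbb F_q$. Up to isomorphism, there are finitely many geometrically integral klt Fano fourfolds $X$ over $\mathbb F_q$ with $rK_X$ Cartier.
\end{corollary}

The proofs run as follows. If the anticanonical volume is large, we construct a rational fibration whose reduced fibers have bounded degree, and along whose fibers anticanonical divisors can be very singular. The model is the argument of Ein, K\"uchle and Lazarsfeld \cite{EKL95} and of Hwang and Keum \cite{HK03}, with test ideals in place of differentiation. We make no separability assumption on the fibration. We then show that on a klt variety its general fibers have no base points in codimension one. Here Lemma \ref{lem:local} takes the place of Koll\'ar--Shokurov connectedness. This bounds the volume in Picard number one. To pass from volumes to bounded families we prove a version of Matsusaka's theorem for normal varieties (compare \cite{KM83,Kol85}).

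\subsection{Organization of the paper}
Section \ref{sec:prelim} fixes conventions. Section \ref{sec:fib} constructs the fibration. Section \ref{sec:mats} bounds polarized normal varieties, and Section \ref{sec:fields} carries this over to generic fibers. Theorems \ref{thm:rankone} and \ref{thm:mfs} are proved at the end of Section \ref{sec:I}, Theorem \ref{thm:batyrev} in Section \ref{sec:II}, and the corollaries in Section \ref{sec:cor}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Varieties and pairs}
Varieties are integral, but need not be geometrically integral. The ground field is $k$ unless another is named. Boundaries are effective $\bQ$-divisors. A pair is klt if every divisor on every normal birational model has positive log discrepancy. If $r(K_X+B)$ is Cartier, these log discrepancies are at least $1/r$. We write $q=p^e$, and $\epsilon(L;x)$ for the Seshadri constant.

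We use Siu's inequality \cite[Theorem 2.2.15]{Laz04}, whose proof works in any characteristic: if $L$ and $M$ are nef on an $n$-fold and $aL^n>nM\cdot L^{n-1}$, then $aL-M$ is big.

\subsection{Bounded classes}
A class of polarized schemes $(X,L)$ over fields of characteristic $p$ is \emph{bounded} if sections of a fixed multiple of $L$ embed each $X$ in a fixed $\bP^N$, with finitely many Hilbert polynomials.

Over algebraically closed fields we use the following consequences of the theory of Chow varieties and Noetherian induction. Reduced subschemes of bounded degree in a bounded class are bounded, as are their intersections and normalizations. In particular, normal varieties $(X,L)$ are bounded if $L^n$ is bounded and a fixed $|jL|$ is free and birational. On a normal member of a bounded class, an effective Weil divisor of bounded degree is dominated by a member of $|jL|$ for a bounded $j$.

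\subsection{Resolution of singularities}
A log resolution is a projective birational morphism from a regular variety, such that the exceptional locus and the preimage of the boundary lie in a simple normal crossing (snc) divisor. Over $F$-finite fields, log resolutions exist in dimension at most $3$ by work of Cossart--Piltant and Cossart--Jannsen--Saito; see \cite[Section 2.2.1]{DW}. Thus the second assumption of Theorem \ref{thm:batyrev} holds when $n\leq4$.

\subsection{Test ideals}
Let $\Tr^e$ be the $e$-th iterate of the Cartier operator on rational top forms. On a normal variety it maps $\sO_X(K_X+qG)$ to $\sO_X(K_X+G)$ for every Weil divisor $G$. Let $u_1,\dots,u_n$ be a $p$-basis of $k(X)$ and put $du=du_1\wedge\dots\wedge du_n$. Every rational function $f$ has an expansion
\begin{equation}\label{eq:expand}
f=\sum_{\alpha\in[0,q)^n}f_\alpha^qu^\alpha,\qquad f_\alpha\,du=\Tr^e\bigl(fu^{(q-1,\dots,q-1)-\alpha}du\bigr).
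\end{equation}

We need test ideals $\tau(\Delta)$ only for effective $\bQ$-divisors on a smooth $n$-fold. They have the following properties; see \cite{HY03,BMS08}.
\begin{enumerate}
\item[(T1)] For any fixed divisor $\Gamma\geq0$ and all $e\gg0$, we have $\Tr^e(\omega(-\lceil q\Delta\rceil-\Gamma))=\tau(\Delta)\omega$.
\item[(T2)] $\tau(\Delta+D)\supseteq\tau(\Delta)(-\lceil D\rceil)$ and $\tau(N\Delta)\subseteq\tau(\Delta)^N$.
\item[(T3)] If $\mult_x\Delta\geq b+n$, then $\tau(\Delta)\subseteq\fm_x^b$.
\item[(T4)] Let $0<\delta\leq1$. If $\mult_x\Delta<\delta$ and $\Theta$ is snc with coefficients in $[0,1-\delta]$, then $\tau(\Theta+\Delta)$ is trivial at $x$.
\end{enumerate}
For (T4), note that for $e\gg0$ a local equation of $\lceil q(\Theta+\Delta)\rceil$ contains a monomial with all exponents less than $q$.

\subsection{Separating jets}
The next lemma is the argument of Musta\c{t}\u{a} and Schwede \cite{MS14}.

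\begin{lemma}\label{lem:jets}
Let $T$ be a normal projective $n$-fold, and $L$ the pullback of an ample Cartier divisor by a birational morphism. Let $x,x'$ be smooth points at which this morphism is an isomorphism. Let $G$ be a Weil divisor with $G-K_T\simq jL+\Delta$, where $\Delta\geq0$ avoids $x,x'$, and $\epsilon(jL;\cdot)>2(n+1)$ at both points. Let $a$ be a section of a multiple of $L$ vanishing at neither point. Then for $e\gg0$ the sections of $\sO_T(G)$ of the form $\Tr^e(a\xi)$, with $\xi$ a global section, separate $1$-jets at $x$ and $x'$ simultaneously.
\end{lemma}

\begin{proof}
The divisor $K_T+q(G-K_T)-\Div a$ is linearly equivalent to $j_qL$ plus an effective divisor avoiding $x,x'$, where $j_q=qj-O(1)$. For $e\gg0$ its sections therefore surject onto $\sO/\fm_x^{(n+1)q}\oplus\sO/\fm_{x'}^{(n+1)q}$. At a smooth point $\Tr^e$ is surjective and $\fm^{(n+1)q}\subseteq(\fm^2)^{[q]}$. The lemma follows.
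\end{proof}

\section{Fibrations with fibers of bounded degree}\label{sec:fib}

In this section $X$ is a normal projective $n$-fold and $L$ is an ample Cartier divisor.

\begin{definition}
An integer $\mu\geq1$ is \emph{admissible} if $K_X\cdot L^{n-1}\leq\mu L^n$, and there are a $p$-basis $u_1,\dots,u_n$ of $k(X)$ and an effective $P\simq\mu L$ with $\Div u_i+P\geq0$ for all $i$.
\end{definition}

Admissible integers exist since $L$ is ample. Fix one, together with $u$ and $P$, and put
\[m=(2n+1)\mu,\qquad V=H^0(X,K_X+mL).\]

\begin{lemma}\label{lem:gen}
Let $\pi:W\to X$ be a projective birational morphism with $W$ normal, and let $0\leq\Delta\simq\delta L$ with $\delta\leq\mu$. There is a subspace $V_\Delta\subseteq V$ such that on the smooth locus of $W$, after trivializing $\pi^*L$ locally,
\[\tau(\pi^*\Delta)\cdot\sO_W(-\lceil2n\pi^*P\rceil)\,du\ \subseteq\ \sO_W\cdot V_\Delta\ \subseteq\ \tau(\pi^*\Delta)\,\omega_W.\]
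\end{lemma}

\begin{proof}
Write $N\Delta=\Div s$ and $NP=\Div t$, where $s,t$ are sections of multiples of $L$. Put $s_q=s^{\lceil q/N\rceil}$ and $t_q=t^{\lceil nq/N\rceil}$. Then $u^\alpha t_q$ is a regular section for every $\alpha\in[0,q)^n$.

Fix $0\neq\theta\in H^0(W,K_W+N'\pi^*L)$ for some $N'$. Then $\theta s_qt_q$ is a section of $K_W+d_q\pi^*L$ with $d_q\leq(n+1)\mu q+O(1)$. Take $e\gg0$, so that $|(qm-d_q)L|$ is free. Let $V_\Delta$ be spanned by
\[\Tr^e(u^\alpha\theta s_qt_qg),\qquad\alpha\in[0,q)^n,\quad g\in H^0(X,(qm-d_q)L).\]
The second inclusion follows from (T1).

For the first, cover the smooth locus by finitely many affine open sets. On each choose a generator $\eta$ of $\omega_W$ and a regular function $a\neq0$ with $a\,du$ regular. Apply \eqref{eq:expand} to $f=at_qf'$, with $f'$ regular. Each $f_\alpha du$ is regular, so
\[\Tr^e(f\theta s_qt_qg)=\sum_\alpha f_\alpha\Tr^e(u^\alpha\theta s_qt_qg)\in\frac{\eta}{du}\,\sO_W\cdot V_\Delta.\]
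By (T1), as $f'$ and $g$ vary the left side generates $\tau(\pi^*\Delta+2n\pi^*P)\eta$. Now apply (T2).
\end{proof}

Let $X_0$ be a dense open subset of the smooth locus which avoids $P$ and on which $du$ generates $\omega_X$. On $X_0$ the space $V_\Delta$ generates exactly $\tau(\Delta)\omega_X$. In particular $V$ is free there.

The moving part $M$ of $|V|$ satisfies $M\cdot L^{n-1}\leq(2n+2)\mu L^n$. Put $A=n(2n+2)+1$. Siu's inequality, applied on the graph of $|V|$, gives $A\mu L\simq M+G$ with $G\geq0$. Remove $G$ from $X_0$. Each nonzero $\sigma\in V$ then determines an effective divisor
\[D_\sigma\simq A\mu L\quad\text{with}\quad D_\sigma=\Div\sigma\ \text{ on }X_0.\]

For $x\in X_0$ and $b\geq1$, let $V(x,b)\subseteq V$ consist of the sections vanishing to order at least $b$ at $x$. Let $\fb(x,b)$ be its base ideal on $X_0$, and $\Bs(x,b)\subseteq X_0$ the zero set of this ideal.

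\begin{lemma}\label{lem:spread}
Let $\lambda\geq1$, and let $0\leq D\simq\mu L$ satisfy $\mult_xD\geq\lambda(b+n)$. Then $\tau(D/\lambda)\subseteq\fb(x,b)$, and $D$ has multiplicity at least $\lambda$ at every point of $\Bs(x,b)$. Consequently
\begin{equation}\label{eq:trans}
\Bs(x',\lambda)\subseteq\Bs(x,A\lambda(b+n))\qquad\text{for all }x'\in\Bs(x,b).
\end{equation}
\end{lemma}

\begin{proof}
By (T3) we have $V_{D/\lambda}\subseteq V(x,b)$, which gives the inclusion of ideals. The multiplicity bound follows from (T4) with $\Theta=0$ and $\delta=1$. For \eqref{eq:trans}, apply this to $D_\sigma/A$ for $\sigma\in V(x,A\lambda(b+n))$.
\end{proof}

\begin{proposition}\label{prop:fib}
Let $\lambda$ be a function on the positive integers with integer values $\lambda(b)\geq b$. There are an integer $b$, bounded in terms of $n$ and $\lambda$, and a dominant rational map $\psi:X\dashrightarrow Z$ to a normal projective variety, with $k(Z)$ algebraically closed in $k(X)$, such that the following holds. Let $x\in X$ be general, let $F_x$ be the closure of the reduced fiber through $x$, and put $f=\dim F_x$. Then:
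\begin{enumerate}
\item $\Bs(x,b)=\Bs(x,\lambda(b))=F_x$ near $x$.
\item $(\mu L)^f\cdot F_x\leq d(b):=((A+1)(b+n))^n$.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Step 1: The fibration.}
Put $b_0=1$ and $b_{i+1}=A\lambda(b_i)(b_i+n)$. On a dense open set $X_1$ the numbers $\dim_x\Bs(x,b_i)$, for $0\leq i\leq n+1$, are independent of $x$. They are non-decreasing in $i$, so those for some $i$ and $i+1$ have the same value $f$. Put $b=b_i$.

Let $x\in X_1$ and let $F$ be an $f$-dimensional component of $\Bs(x,b)$ through $x$. It is also a component of $\Bs(x,b_{i+1})$. For general $x'\in F$, \eqref{eq:trans} gives
\[\Bs(x',b)\subseteq\Bs(x',\lambda(b))\subseteq F\quad\text{near }x'.\]
Since $x'\in X_1$, the first set has dimension $f$ at $x'$. So both inclusions are equalities.

Such points $x'$ are dense in $X$. By constructibility, for all $x$ in a dense open set the sets $\Bs(x,b)$ and $\Bs(x,\lambda(b))$ agree near $x$ and have a single component through $x$. Call its closure $F_x$. We have shown that $F_{x'}=F_x$ for general $x'\in F_x$.

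The map sending $x$ to the Chow point of $F_x$ has constructible graph. After composition with a power of Frobenius it is a morphism on a dense open set, and there its fibers are the $F_x$. Let $Z$ be a normal projective model of the algebraic closure in $k(X)$ of the function field of the image. This proves (1).

\emph{Step 2: The degree.}
Put $F=F_x$, $\fb=\fb(x,b)$ and $\ell=n-f$. Let $N$ be large and divisible, and put $N'=(A+1)N$. Suppose that $s\in H^0(X,N'\mu L)$ vanishes to order at least $N'(b+n)$ at $x$. By (T2) and Lemma \ref{lem:spread}, on $X_0$ we have
\[s\in\tau(\Div s)\subseteq\tau(\tfrac1{N'}\Div s)^{N'}\subseteq\fb^{N'}.\]
So the image of $H^0(X,N'\mu L)$ in $\sO_{X,F}/\fb^N$ has dimension at most $\binom{N'(b+n)+n-1}{n}$.

Choose $\sigma_1,\dots,\sigma_\ell\in V(x,b)$ generating a reduction of $\fb\sO_{X,F}$. Choose $\sigma_0\in V$ not vanishing on $F$. Let $g$ run through lifts to $X$ of a basis of $H^0(F,N\mu L)$. Up to a common unit on $X_0$, the products
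\[g\,\sigma_0^{N-|\beta|}\sigma_1^{\beta_1}\cdots\sigma_\ell^{\beta_\ell},\qquad|\beta|<N,\]
are sections of $N'\mu L$. They are linearly independent modulo $\fb^N$, because $\sigma_1,\dots,\sigma_\ell$ are algebraically independent in the fiber cone of $\fb\sO_{X,F}$. There are $\binom{N+\ell-1}{\ell}h^0(F,N\mu L)$ of them. Comparing the coefficients of $N^n$ gives (2).
\end{proof}

If $f=0$, then $x$ is an isolated point of the intersection of the $D_\sigma$ with $\sigma\in V(x,\lambda(b))$. Hence
\begin{equation}\label{eq:f0}
f=0\quad\Longrightarrow\quad\epsilon(L;x)\geq\lambda(b)/(A\mu).
\end{equation}

\begin{theorem}\label{thm:sesh}
There is a constant $C_n$, depending only on $n$, with the following properties.
\begin{enumerate}
\item If $K_X\cdot L^{n-1}\leq\kappa L^n$ for an integer $\kappa\geq1$, then $\epsilon(L;x)\geq1/(C_n\kappa)$ for general $x$.
\item In all cases $K_X\cdot L^{n-1}\geq-C_nL^n$.
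\end{enumerate}
\end{theorem}

\begin{proof}
Let $\mu$ be the least admissible integer. The divisors $\Div(u_i-u_i(x))+P$ show that $\epsilon(L;x)\geq1/\mu$ for $x\in X_0$. So for (1) it is enough to bound $\mu/\kappa$.

Apply Proposition \ref{prop:fib} with $\lambda(b)=\max\{b,4n(n+1)A\}$. If $f\geq1$, then $\mu\leq d(b)$ because $L$ is Cartier. Suppose that $f=0$, and put $j=\lfloor\mu/2n\rfloor+1$. By \eqref{eq:f0} and Lemma \ref{lem:jets}, $|K_X+jL|$ separates $1$-jets at a general point. Ratios of its sections then give a $p$-basis. By Siu's inequality for its moving part, $n(j+\kappa)+1$ is admissible. Thus $\mu\leq\mu/2+n+n\kappa+1$, which proves (1).

For (2) we may assume that $K_X\cdot L^{n-1}\leq0$. By (1) and Lemma \ref{lem:jets}, $|K_X+jL|\neq\emptyset$ for some $j$ depending only on $n$.
\end{proof}

\section{Polarized normal varieties}\label{sec:mats}

In this section $C$ denotes a bounded positive integer, which may change from line to line.

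\begin{theorem}\label{thm:mats}
Fix $n$, $v$ and $p$. The pairs $(X,L)$, where $X$ is a normal projective $n$-fold and $L$ is an ample Cartier divisor with $L^n\leq v$ and $K_X\cdot L^{n-1}\leq v$, form a bounded class.
\end{theorem}

We glue sections up to Frobenius, as Keel does in \cite{Kee99}. We lift them using the principle of Hochster and Huneke \cite{HH90} that test elements annihilate local cohomology.

Let $g:Y\to X$ be finite and let $R\subseteq Y\times_XY$ be a closed subset. A section $s$ of $jg^*L$ is \emph{$R$-invariant} if $s(y)=s(y')$ for all closed points $(y,y')\in R$.

\begin{lemma}\label{lem:glue}
Suppose that $Y$ is reduced and projective, and that $(Y,g^*L,R)$ varies in a bounded class. No bound on $X$ is assumed. Then there is a bounded $j$ such that, for each $x\in X$, some $R$-invariant section of $jg^*L$ vanishes nowhere on $g^{-1}(x)$.
\end{lemma}

\begin{proof}
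We use induction on $d=\dim Y$, starting with $Y=\emptyset$. A section on the normalization $Y^\nu$ which is constant on the fibers of $Y^\nu\to Y$ has a $p^e$-th power coming from $Y$. By Noetherian induction $e$ is bounded. So we may replace $Y$ by $Y^\nu$, and $R$ by the preimage of the union of $R$ and the diagonal.

Let $Y_d$ be the union of the $d$-dimensional components of $Y$. Let $G$ be the normalization of $g(Y_d)$. The finite morphism $h:Y_d\to G$ has degree at most $(g^*L)^d$ over each component. It is universally open since $G$ is normal. So $R_0=(Y_d\times_GY_d)_\red$ has pure dimension $d$ and bounded degree, and is bounded.

The components of $R$ not contained in $R_0$ have dimension less than $d$. Take the union of their projections to $Y$ and of $Y\setminus Y_d$, and let $Y'$ be its saturation under $R_0$. Then $Y'$ is bounded and $\dim Y'<d$. Apply the inductive hypothesis to $Y'$ and $(R\cup R_0)\cap(Y'\times Y')$. A bounded power of the resulting section extends to a section $s$ on $Y$ vanishing nowhere on $g^{-1}(x)$.

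Let $N$ be a bounded common multiple of the degrees of $h$. Define $s'=h^*\operatorname{Nm}_h(s)^{N/\deg h}$ over each component of $G$, and $s'=s^N$ on $Y\setminus Y_d$. Then $s'$ is $R_0$-invariant and vanishes nowhere on $g^{-1}(x)$. It equals $s^N$ on $Y'$, since $s$ is constant on the fibers of $h$ there. So $s'$ is $R$-invariant.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:mats}]
We use induction on $n$. The case of curves is clear, so let $n\geq2$.

\emph{Step 1: $CL-K_X$ is $\bQ$-linearly equivalent to an effective divisor.}
By Theorem \ref{thm:sesh}, there is a bounded $j$ with $\epsilon(jL;x)>2(n+1)$ for general $x$. Then $|K_X+jL|$ is birational by Lemma \ref{lem:jets}. Let $(X',H)$ be the normalization of its image, and $T$ the normalized graph of $X\dashrightarrow X'$. On $T$ the divisor $CL-H$ is big by Siu's inequality. So $H^n$ and $L\cdot H^{n-1}$ are bounded, and $(X',H)$ is bounded.

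By Lemma \ref{lem:jets} there are divisors $G_i\in|K_T+(j+i)L|$ for $i=0,1$. Their pushforwards to $X'$ have bounded degree, so they are dominated by divisors $H_i\in|CH|$. On $T$ put
\[\Gamma=H_1-G_1+G_0\sim CH-L.\]
The pushforward of $\Gamma$ to $X'$ is effective, and $-\Gamma$ is ample over $X'$. By the negativity lemma $\Gamma$ is effective, and it contains every divisor contracted over $X'$. Thus $G_0$ is supported in $H_0+\Gamma$.

The pushforward of $G_0$ to $X$ has bounded degree, hence bounded coefficients. So it is dominated by the pushforward of $C(H_0+\Gamma)$. Since $CL-H$ is big, the claim follows.

\emph{Step 2: A test element of bounded degree.}
Let $S=\bigoplus_iH^0(X,iL)$, and let $S'\subseteq S$ be a graded Noether normalization. Choose a homogeneous $0\neq a\in S'$ such that $aS$ lies in a free $S'$-submodule of $S$. Then $a$ annihilates $H^2_I(S)$ for every ideal $I\subseteq S'$ of height at least $3$.

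By Step 1 and Lemma \ref{lem:jets}, there is a bounded $j_1$ such that $|j_1L|$ is birational and has a nonzero section $c=\Tr^e(a\xi)$. Define an $S$-linear map $\phi:\Fr^e_*S\to S$ by $s\mapsto\Tr^e(s\xi)$ in degrees congruent to $\deg a$ modulo $q$, and by zero in the other degrees. For $\eta\in H^2_I(S)$ we have $c\eta=\phi(a\Fr^e\eta)$. Hence
\begin{equation}\label{eq:kill}
c\cdot H^2_I(S)=0\quad\text{whenever $I$ has height at least $3$.}
\end{equation}

\emph{Step 3: The divisor of $c$.}
Write $D=\Div c=\sum m_iD_i$, and let $\nu:Y=\coprod Y_i\to D_\red$ be the normalization. For a sheaf $\mathcal G$ supported on $D$, let $a_1(\mathcal G)$ be the coefficient of $t^{n-2}/(n-2)!$ in $\chi(\mathcal G(tL))$. The number $a_1(\sO_D)$ is determined by $j_1$, $L^n$ and $K_X\cdot L^{n-1}$, so it is bounded. Theorem \ref{thm:sesh}(2) gives
\[a_1(\nu_*\sO_{Y_i})=-\tfrac12K_{Y_i}\cdot L^{n-2}\leq C.\]

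Cut $X$ by $n-2$ generic members of a very ample $|NL|$. This gives a normal surface over a purely transcendental extension of $k$, and the operation commutes with normalization. For Weil divisors $G,G'$, let $G\cdot G'$ be Mumford's intersection number on this surface, divided by $N^{n-2}$.

Pass from $D_\red$ to $D$ in steps $D'\mapsto D'+D_i$. The corresponding graded piece $\sO(-D')/\sO(-D'-D_i)$ is torsion free of rank one on $D_i$. On the surface it embeds in a line bundle on the normalized curve, of normalized degree at most $-D'\cdot D_i$. So its coefficient $a_1$ is at most $-D'\cdot D_i+C$. Summing over the steps,
\[\sum-D'\cdot D_i=\tfrac12\Bigl(D_\red^2-D^2+\sum(m_i-1)D_i^2\Bigr)\leq C\]
by the Hodge index theorem. Hence $a_1(\sO_{D_\red})\geq-C$.

Let $\xi$ run through the non-normal codimension one points of $D_\red$, and let $\delta_\xi$ be the length of $\nu_*\sO_Y/\sO_{D_\red}$ at $\xi$. Then
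\[\sum_\xi\delta_\xi\,(L^{n-2}\cdot\overline\xi)+\tfrac12\sum_iK_{Y_i}\cdot L^{n-2}=-a_1(\sO_{D_\red})\leq C.\]
The terms of the second sum are bounded below. So the first sum and each $K_{Y_i}\cdot L^{n-2}$ are bounded. By induction $Y$ is bounded.

Let $\sO$ be the local ring of $D_\red$ at $\xi$, with maximal ideal $\fm$ and normalization $\widetilde\sO$. The algebra $\widetilde\sO/\fm\widetilde\sO$ has length at most $\delta_\xi+1$ over $\sO$. So the closure $R$ of the set of points of $Y\times_XY$ lying over the points $\xi$ has bounded degree.

\emph{Step 4: Freeness.}
Let $x\in D$. Take an $R$-invariant section $s$ as in Lemma \ref{lem:glue}. Let $E$ be the quotient of $\widetilde\sO$ by its Jacobson radical $\mathfrak r$. The element $s\otimes1-1\otimes s$ of $E\otimes_{k(\xi)}E$ is nilpotent. So the image of $s^q$ in $E$ lies in $k(\xi)$ once $q\geq(\delta_\xi+1)^2$. Also
\[\mathfrak r^{\delta_\xi(\delta_\xi+1)}\subseteq\fm^{\delta_\xi}\widetilde\sO\subseteq\sO.\]
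Hence a bounded Frobenius power of $s$ is a section on $D_\red\setminus\Sigma$, where $\Sigma$ is closed of codimension at least $3$ in $X$. Raising it to a further power $q\geq2\max m_i$ lifts it to a section $s'$ on $2D\setminus\Sigma$.

Let $I\subseteq S'$ be the contraction of the ideal of the cone over $\Sigma$, vertex included. It has height at least $3$. View $s'$ as a function on $\Spec(S/c^2)\setminus V(I)$. The obstruction to lifting it to $S$ lies in $H^2_I(S)$. The obstruction to lifting $s'$ modulo $c$ is $c$ times this class, and it vanishes by \eqref{eq:kill}. We obtain a section of a bounded multiple of $L$ which does not vanish at $x$.

Outside $D$ the section $c$ does not vanish. So a bounded multiple of $L$ is free and birational, and the theorem follows.
\end{proof}

\section{Field extensions}\label{sec:fields}

We now pass from reduced geometric fibers to generic fibers. We start with a compactness statement.

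\begin{lemma}\label{lem:ultra}
Fix $p,\ell,f,N,d$. Consider normal projective varieties $F$ of dimension $f$ over infinite fields $K$ with $[K:K^p]=p^\ell$, equipped with a finite birational morphism onto a subvariety of $\bP^N_K$ of degree at most $d$. Let $L$ be the pullback of $\sO(1)$.
\begin{enumerate}
\item The pairs $(F,L)$ form a bounded class.
\item Assume that log resolutions exist in dimension $f$ over $F$-finite fields. Let $B_F$ be a reduced divisor of bounded degree on $F$. Then $(F,B_F)$ has a log resolution carrying a very ample divisor $H$ with $L\cdot H^{f-1}$ bounded.
\end{enumerate}
\end{lemma}

\begin{proof}
A subvariety of degree at most $d$ is a component of the scheme cut out by the monic equations of the coordinates over a linear Noether normalization. These equations have degree at most $d$. By \cite{DS84}, over any field, the minimal primes of an ideal generated in bounded degree are generated in bounded degree, and primality in bounded degree is a first-order condition.

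Suppose that one of the bounds fails along a sequence $F_i/K_i$. Let $K_\infty$ be a non-principal ultraproduct of the $K_i$. Then $[K_\infty:K_\infty^p]=p^\ell$. By the first paragraph, the images of the $F_i$ and of their divisors define a variety and a divisor over $K_\infty$. Take its normalization, and in case (2) a log resolution, with projective embeddings.

These objects are given by finitely many equations, which define objects over almost all $K_i$. Hilbert polynomials, integrality, finiteness, birationality and the condition $S_2$ pass to almost all $i$. So do regularity, the condition $R_1$ and the snc condition. Indeed, Zariski's Jacobian criterion expresses them through derivatives with respect to the coordinates and to a $p$-basis of the field, and these derivatives are definable from the $p$-basis. This gives uniform bounds for almost all $i$, a contradiction.
\end{proof}

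The next proof uses the drop of the canonical divisor under inseparable base change. The idea goes back to Tate; see \cite{Tan21,PW22,JW21} for higher dimensions.

\begin{proposition}\label{prop:generic}
Fix $p,\ell,f,\mu,d$. Let $K$ be the function field of an $\ell$-dimensional variety over $k$. Let $F$ be a normal projective variety of dimension $f\geq1$ over $K$ with $H^0(F,\sO_F)=K$. Let $L$ be an ample Cartier divisor with $|\mu L|$ birational, and let $Y$ be the normalization of $(F\otimes_K\overline K)_\red$. If $(L|_Y)^f\leq d$ and $K_F|_Y\cdot(L|_Y)^{f-1}\leq d$, then $(F,L)$ lies in a bounded class.
\end{proposition}

\begin{proof}
Put $K_e=K^{1/p^e}$, and let $F_e$ be the normalization of $(F\otimes_KK_e)_\red$. The $e$-th Frobenius identifies its function field $E$ with $K\cdot K(F)^{p^e}\subseteq K(F)$. So $K_e$ is algebraically closed in $E$.

Let $\mathcal N\subseteq\Omega_{F_e/k}$ be the saturated subsheaf spanned by $\Omega_{K_e/k}$ on the regular locus. It is generically generated by global sections, so its determinant is given by an effective divisor $C_e$. The quotient of $F_e$ by the foliation $\mathcal F=\mathcal N^\perp$ has function field $K_eE^p$, and Frobenius identifies it with $F_{e+1}$. The canonical divisor of the quotient pulls back to $K_{F_e}-(p-1)c_1(\mathcal F)$ by \cite{Eke87}. Since $c_1(\mathcal F)=C_e-K_{F_e}$, we obtain on $Y$
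\begin{equation}\label{eq:drop}
K_{F_{e+1}}\simq K_{F_e}-(1-1/p)C_e.
\end{equation}

For $e\gg0$ we have $Y=F_e\otimes_{K_e}\overline K$. So $K_Y\cdot L^{f-1}\leq d$, and $Y$ is bounded by Theorem \ref{thm:mats}. Each nonzero $C_e$ has degree at least $1$ on $Y$. By \eqref{eq:drop} and Theorem \ref{thm:sesh}(2), we get $C_e=0$ for some bounded $e$.

We claim that for this $e$ a $p$-basis $z_1,\dots,z_\ell$ of $K_e$ has linearly independent differentials over $E$. Suppose not, and let $dz_1,\dots,dz_s$ be a maximal independent subset. Every section of $\det\mathcal N$ is constant, so for $j>s$ we have $dz_j=\sum_{i\leq s}a_{ji}dz_i$ with $a_{ji}\in K_e$. Thus $K_e\subseteq E^p(z_1,\dots,z_s)$, and the derivations $\partial/\partial z_i$ of this field over $E^p$ preserve $K_e$.

Write $z_\ell=\sum g_\alpha z^\alpha$, with $\alpha\in[0,p)^s$ and $g_\alpha\in E^p$. Each $g_\alpha$ is a $K_e$-linear combination of iterated derivatives of $z_\ell$. So $g_\alpha\in K_e\cap E^p=K_e^p$. This contradicts the $p$-independence of the $z_i$, and proves the claim.

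The claim and $C_e=0$ show that $F_e$ is smooth over $K_e$ in codimension one. So it is geometrically normal, and $Y=F_e\otimes_{K_e}\overline K$. Hence a bounded multiple of $L$ is free on $F_e$. Taking $p^e$-th powers of sections gives the same on $F$. Moreover the geometric multiplicity of $F$ is at most $[K_e:K]=p^{e\ell}$, so the degree of $F$ over $K$ is bounded.

Take a bounded multiple of $L$ which is free and birational. Suitable $f+1$ sections give a finite map to $\bP^f_K$ of bounded degree. Boundedly many further sections then generate the function field. Now apply Lemma \ref{lem:ultra}(1).
\end{proof}

\section{Boundedness I: Mori fiber spaces}\label{sec:I}

\subsection{A local lemma}
This is where positivity of log discrepancies first enters.

\begin{lemma}\label{lem:local}
Let $(X,B)$ be an $n$-dimensional pair, and $\pi:W\to X$ a projective birational morphism with $W$ normal. Let $E\subseteq W$ be a prime divisor of log discrepancy $a\geq\epsilon$, where $0<\epsilon\leq1$. Let $w\in E$ be a closed point near which $W$ and $E$ are smooth and $K_W+(1-a)E=\pi^*(K_X+B)$. Suppose that there are an ideal $\fJ\subseteq\sO_X$ and integers $C\geq1$ and $t\geq4(n+1)C/\epsilon$ such that:
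\begin{enumerate}
\item $\fJ\sO_{W,w}\subseteq\fm_w^t$;
\item $\fJ\sO_W\supseteq\sO_W(-CE)$ on a punctured neighborhood of $w$.
\end{enumerate}
Then $E$ is not $\pi$-exceptional.
\end{lemma}

\begin{proof}
We may assume that $X=\Spec R$ and that $r(K_X+B)$ is principal for some $r$. Choose a $\pi$-ample invertible ideal $\mathcal A\subseteq\sO_W$. The sheaf $\bigoplus_j\fJ^j\sO_W$ is a finitely generated module over a polynomial algebra on $\sO_W$. So by Serre vanishing, after replacing $\mathcal A$ by a power, $H^1(W,\fJ^j\mathcal A)=0$ for all $j\geq0$.

By (2), the image of $\mathcal A(-CjE)$ in $\mathcal A/\fJ^j\mathcal A$ is supported at $w$ in a neighborhood of $w$. So its germs at $w$ extend to global sections of $\mathcal A/\fJ^j\mathcal A$, and these lift to $H^0(W,\mathcal A)\subseteq R$. By (1),
\begin{equation}\label{eq:approx}
\mathcal A(-CjE)_w\subseteq R+\fm_w^{tj}\qquad\text{for all }j.
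\end{equation}

Choose a top form $\omega$ which is regular on $X$ and near $w$. Take $K_X=\Div\omega$, and write $\omega=v\eta$, where $\eta$ generates $\omega_W$ at $w$. We define a map $\Psi:\sO_{W,w}\to\sO_{W,w}$ in two cases.

If $a>1$, put $\Psi(y)=\Tr^e(y\omega)/\eta$. A form which is regular on $X$ vanishes to order at least $a-1$ along $E$. So $\Psi(R)\subseteq\fm_w$.

If $a\leq1$, write $r(K_X+B)=\Div g$ and put
\[\Psi(y)=\Tr^e(g^{\lceil q/r\rceil}y\omega)/\omega=\Tr^e(g^{\lceil q/r\rceil}v^{1-q}y\eta)/\eta.\]
The first expression shows that $\Psi(R)\subseteq R$. Near $w$, the divisor of $g^{\lceil q/r\rceil}v^{1-q}$ is
\[(r\lceil q/r\rceil-q+1)\,\pi^*(K_X+B)+(q-1)(1-a)E.\]

In both cases $\Psi(y)=\Tr^e(v_qy\eta)/\eta$, where $0\leq\Div v_q\leq q(1-\epsilon)E+\Gamma$ for a fixed divisor $\Gamma$. Take $e\gg0$ and $j=\lfloor\epsilon q/2C\rfloor$. Since $\tau((1-\epsilon/2)E)$ is trivial, (T1) gives $\Psi(\mathcal A(-CjE)_w)=\sO_{W,w}$. Since $tj\geq(n+1)q$, we have $\Psi(\fm_w^{tj})\subseteq\fm_w^2$. Thus \eqref{eq:approx} gives
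\[\Psi(R)+\fm_w^2=\sO_{W,w}.\]
This excludes $a>1$. For $a\leq1$ it shows that $R\to\sO_{W,w}/\fm_w^2$ is surjective. So $\pi$ is unramified at $w$, and $E$ is not contracted.
\end{proof}

\subsection{The fibration on a klt variety}\label{ss:setup}
Let $(X,B)$ be a projective klt pair of dimension $n$ with $r(K_X+B)$ Cartier. Let $L$ be an ample Cartier divisor with $L-(K_X+B)$ ample.

By Theorem \ref{thm:sesh} and Lemma \ref{lem:jets}, there is an integer $\mu$, depending only on $n$, such that $|\mu L|$ embeds a dense open subset of $X$. It is admissible, with $u_i=h_i/h_0$ and $P=\Div h_0$ for suitable $h_i\in H^0(X,\mu L)$. We use the notation of Section \ref{sec:fib} for this $\mu$. Note that $h_0^{2n+1}du\in V$. Put
\[M=r(K_X+B)+rmL,\qquad c=(h_0^{2n+1}du)^r\in H^0(X,M).\]

Let $b$ and $\psi:X\dashrightarrow Z$ be given by Proposition \ref{prop:fib} for a function $\lambda$. We write $F_z$ for the closure of the reduced fiber over a general $z\in Z$. Let $W$ be a normal projective birational model of $X$ with morphisms $\pi:W\to X$ and $\varphi:W\to Z$. We consider the following condition on a number $\rho\geq1$.

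\begin{enumerate}
\item[$(*)$] For general $z$, every smooth point $w$ of $W$ over $z$, and every effective $D\simq\delta L$ not containing $F_z$, we have $\mult_w\pi^*D\leq\rho\delta$.
\end{enumerate}

Suppose that for general $z$ the reduced fiber $(W_z)_\red$, or its normalization, has a very ample divisor $H$ with $L\cdot H^{f-1}\leq\rho$. Then $(*)$ holds, as one sees by intersecting $D$ with a general complete intersection curve through $w$.

\begin{lemma}\label{lem:ideal}
Assume that $\dim Z\geq1$, that $(*)$ holds, and that $\lambda(b)\geq(\rho A\mu+2)(t+n)(b+n)$. For general $z$ there is a subspace of $H^0(X,M)$ whose base ideal $\fJ$ has these properties:
\begin{enumerate}
\item $\fJ$ has order at least $t$ along $F_z$;
\item $c\in\fJ\sO_W$ at all smooth points of $W$ over a punctured neighborhood of $z$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $z=\psi(x)$ with $x$ general, so that $\psi$ is open near $x$. Consider the divisors $D_\sigma$ with $\sigma\in V(x,\lambda(b))$. By Lemma \ref{lem:spread}, each has multiplicity at least $\lambda(b)/(b+n)$ along $F_z$. By Proposition \ref{prop:fib}(1), for every $z'\neq z$ near $z$, one of them does not contain $F_{z'}$.

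Let $\Delta_0$ be the average of $N\gg0$ general such divisors. At a given point, the multiplicity of $\pi^*D_\sigma$ exceeds its minimum only for $\sigma$ in a proper linear subspace. By a dimension count, at each point this happens for at most $n$ of the chosen divisors. All these multiplicities have a bound independent of $N$. So
\[\mult_w\pi^*\Delta_0\leq\min_\sigma\mult_w\pi^*D_\sigma+1\]
at every smooth point $w$ of $W$.

Put $\Delta=\Delta_0/(\rho A\mu+2)$. It has multiplicity at least $t+n$ along $F_z$. By $(*)$, its pullback has multiplicity less than $1$ at the smooth points over a punctured neighborhood of $z$. Take the span of the $r$-fold products of elements of $V_\Delta$, and apply Lemma \ref{lem:gen}, (T3) and (T4).
\end{proof}

\begin{theorem}\label{thm:key}
There is a function $\lambda_0$, depending only on $n,r,p$, such that the following holds whenever $\lambda\geq\lambda_0$ and $f\geq1$. Let $W$ be the normalized graph of $\psi$. Then no $\pi$-exceptional divisor on $W$ dominates $Z$. Moreover, the generic fiber $(F,L)$ of $\varphi$ lies in a bounded class depending only on $n,r,p,b$.
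\end{theorem}

\begin{proof}
In this proof, bounded means bounded in terms of $n,r,p,b$. Put $d=d(b)$ and $\ell=\dim Z$.

\emph{Step 1: The reduced fibers.}
The image of $F_z$ under $|\mu L|$ has degree at most $d$. Cones over this image cut it out scheme-theoretically at its generic point. So there are $\ell$ members of $|d\mu L|$ which meet transversally at the generic point of $F_z$. Apply adjunction to them in turn, each time passing to the normalization of the component containing $F_z$. The different is effective \cite[Proposition 4.5]{Kol13}. So on the normalization $F_z^\nu$ we get
\[K_{F_z^\nu}+B'\simq(K_X+B+\ell d\mu L)|_{F_z^\nu},\qquad B'\geq0.\]
Hence $K_{F_z^\nu}\cdot L^{f-1}\leq(1+\ell d\mu)d$. By Theorem \ref{thm:mats}, $(F_z^\nu,L)$ is bounded. The morphism $(W_z)_\red\to F_z$ is finite and birational, so $(*)$ holds on $W$ with a bounded $\rho$.

\emph{Step 2: Horizontal divisors.}
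Suppose that an exceptional divisor $E$ dominates $Z$. Then $\ell\geq1$. Let $w\in E$ be a general closed point, and put $z=\varphi(w)$ and $y=\pi(w)$. Near $w$ the divisor of $c$ is a multiple of $E$. Since $r(m+1)L-M$ is ample, $(*)$ bounds this multiple by $C=\lceil\rho r(m+1)\rceil$.

Put $t=4(n+1)rC$. This number is bounded, so we may choose $\lambda_0(b)$ such that Lemma \ref{lem:ideal} applies. Let $\fJ$ be the resulting ideal, and put $\fJ'=\fJ+\fm_y^t$.

The fiber $W_z$ is irreducible, so $\fJ'\sO_{W,w}\subseteq\fm_w^t$. Near $w$, the ideal $\fJ'\sO_W$ contains $\sO_W(-CE)$ outside $W_z$. It is trivial along $W_z\setminus\{w\}$ near $w$, because $W_z\to X$ is finite. This contradicts Lemma \ref{lem:local} with $\epsilon=1/r$.

\emph{Step 3: The generic fiber.}
By Step 2, $(K_X+B)|_F=K_F+B_F$ with $B_F\geq0$. So the pullback of $K_F$ to the normalization of the reduced geometric fiber has degree at most $d$. The system $|\mu L|$ is birational on $F$, since it is birational on $X$. Now apply Proposition \ref{prop:generic}.
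\end{proof}

\begin{lemma}\label{lem:positive}
Suppose that $L=-r(K_X+B)+g^*H$, where $g:X\to S$ is a morphism with $\dim S<n$ and $H$ is ample. If $\lambda(b)>2r(n+1)A\mu$, then $f\geq1$.
\end{lemma}

\begin{proof}
We have $g^*H-K_X=\frac1rL+B+(1-\frac1r)g^*H$. If $f=0$, then \eqref{eq:f0} and Lemma \ref{lem:jets} show that $|g^*H|$ separates $1$-jets at a general point. This is impossible, since $g^*H$ is not big.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:rankone} and \ref{thm:mfs}]
Fix a function $\lambda$, depending only on $n,r,p$, to which Theorem \ref{thm:key} and Lemma \ref{lem:positive} apply. Then $b$ takes finitely many values, whatever $L$ is. Let $N$ exceed all the corresponding $d(b)$.

Choose an ample Cartier divisor $H$ on $S$ with $-(r+1)(K_X+B)+g^*H$ ample. Put
\[L=-r(K_X+B)+2Ng^*H.\]
Then $L-(K_X+B)$ and $L-Ng^*H$ are ample. Let $\psi$ and its normalized graph $W$ be as above. If $g$ did not contract a general $F_z$ to a point, we would have
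\[L^f\cdot F_z\geq Ng^*H\cdot L^{f-1}\cdot F_z\geq N>d(b).\]
So $F_z$ is contracted by $g$. It has positive dimension by Lemma \ref{lem:positive}.

Since $X$ is $\bQ$-factorial, the exceptional locus of $\pi$ has pure codimension one. By Theorem \ref{thm:key} it is disjoint from a general fiber of $\varphi$.

Suppose that $\psi$ is not constant on a general fiber $G$ of $g$. For a general hyperplane section $H_Z$ of $Z$, the divisor $D=\pi_*\varphi^*H_Z$ then meets $G$ without containing it. So $D$ is positive on some curve contracted by $g$. But $D$ is disjoint from a general $F_z$, so it is zero on another such curve. This contradicts $\rho(X/S)=1$.

Thus $\psi$ and $g$ have the same general fibers as sets. Both $k(Z)$ and $k(S)$ are algebraically closed in $k(X)$, so they are equal. The generic fiber of $g$ is therefore $F$, which is bounded by Theorem \ref{thm:key}. Its embedding spreads out to a flat family over a dense open subset of $S$, so the general fibers are bounded too.
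\end{proof}

\section{Boundedness II: arbitrary Picard number}\label{sec:II}

In higher Picard number $X$ may well carry fibrations. We must show that divisors cannot be too singular along their fibers. The iteration in Step 4 below is in the spirit of Siu's extension argument \cite{Siu98} and of Ejiri's use of the absolute Frobenius on generic fibers \cite{Eji23}.

\begin{proof}[Proof of Theorem \ref{thm:batyrev}]
We may assume that $k$ is uncountable. Fix a rational top form $\omega$, take $K_X=\Div\omega$, and put $L=-r(K_X+B)$. It is enough to bound $L^n$. Indeed, Theorem \ref{thm:mats} then bounds $X$, and hence also the degree of the integral divisor $rB$.

We use the notation of Section \ref{ss:setup}, so that $M=(rm-1)L$. We will choose $\lambda$, depending only on $n,r,p$, such that $Z$ is a point. Proposition \ref{prop:fib}(2) then bounds $L^n$. Suppose that $\ell=\dim Z\geq1$, and put $K=k(Z)$.

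\emph{Step 1: A bounded resolution of the generic fiber.}
Take $\lambda$ large enough for Theorem \ref{thm:key} and Lemma \ref{lem:positive}. The generic fiber $F$ is bounded in terms of $n,r,p,b$, and so is the degree of $rB_F$. In particular the general fibers have multiplicity at most a bounded number $Q$.

Since $\dim F\leq n-1$, Lemma \ref{lem:ultra}(2) gives a log resolution $F'\to F$. Extend it to a normal projective model, which we now call $W$. Write $K_W+B'=\pi^*(K_X+B)$. Over a dense open subset of $Z$, the variety $W$ is smooth and $B'$ is snc with coefficients at most $1-1/r$. Condition $(*)$ holds with $\rho$ bounded in terms of $n,r,p,b$.

Put $\epsilon=1/(2r\rho)$, and choose an integer $t_0$ with
\begin{equation}\label{eq:t0}
\epsilon(t_0-1)>(n+1)rm.
\end{equation}
Both $Q$ and $t_0$ depend only on $n,r,p,b$. So we may choose $\lambda$ such that Lemma \ref{lem:ideal} applies with $t=Qt_0$.

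\emph{Step 2: Sections with prescribed behavior along a fiber.}
Choose an ample Cartier divisor $N_0\pi^*L-E_0$ on $W$ with $E_0\geq0$ and with a nonzero section $s_0$. We view $s_0$ as an element of $H^0(X,N_0L)$. Let $z\in Z$ be very general, and let $\fJ$ be given by Lemma \ref{lem:ideal}. Then $\fJ\sO_W\subseteq\fm_z^{t_0}\sO_W$. Indeed, this holds at the generic point of $W_z$, and the thickened fiber has no embedded points.

The ideal $\fJ$ is generated by sections of $M$. As in the proof of Lemma \ref{lem:local}, Serre vanishing gives an $N$ such that
\[H^1\bigl(W,\fJ^\nu\sO_W(\nu\pi^*M+N(N_0\pi^*L-E_0))\bigr)=0\qquad\text{for all }\nu\geq0.\]
Fix $\nu\geq NN_0$ and put $s=c^\nu s_0^N$. This is a section of $jL$, where $j\leq\nu rm$.

Let $g\in\sO_{Z,z}$. By Lemma \ref{lem:ideal}(2), over a neighborhood of $z$ the class of $sg$ modulo $\fJ^\nu$ is supported on $W_z$. So it lifts to a global section. Thus
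\begin{equation}\label{eq:fiberjets}
sg\in H^0(X,jL)+\fm_z^{t_0\nu}\sO_W(j\pi^*L)\qquad\text{for all }g\in\sO_{Z,z}.
\end{equation}
For fixed $(\nu,N)$ this is a constructible condition on $z$. There are countably many such pairs and $z$ is very general. So \eqref{eq:fiberjets} also holds after extending scalars to $K$, at the tautological $K$-point of $Z$.

\emph{Step 3: Leading coefficients.}
Let $z_1,\dots,z_\ell$ be a $p$-basis of $K$. Let $\sO$ be the local ring of $X\times Z$ at the generic point of the graph of $\psi$. It is regular, with residue field $k(X)$ and parameters $\zeta_i=z_i\otimes1-1\otimes z_i$.

For a Weil divisor $G$ on $X$ and an integer $i\geq0$, let $\Lambda(G,i)$ be the set of $y\in k(X)$ with the following property: for every monomial $\zeta^\beta$ of degree $i$, some element of $H^0(X,G)\otimes_kK$ is congruent to $y\zeta^\beta$ modulo $(\zeta)^{i+1}$. This is a $K$-vector space, and
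\[\Lambda(G,0)=K\cdot H^0(X,G),\qquad\Lambda(G,i)\cdot\Lambda(G',i')\subseteq\Lambda(G+G',i+i').\]
Since $H^0(X,G)$ has finite dimension and $\ell\geq1$, we have $\Lambda(G,i)=0$ for $i\gg0$. By Step 2,
\begin{equation}\label{eq:s}
s\in\Lambda(jL,i)\qquad\text{for }0\leq i<t_0\nu.
\end{equation}

Put $\Phi(y)=\Tr^e(y\omega)/\omega$. It maps $H^0(X,qG+(1-q)K_X)$ to $H^0(X,G)$. Consider the analogous operator on $X\times Z$ for the form $\omega\wedge d(1\otimes z)=\pm\,\omega\wedge d\zeta$. It is the tensor product of $\Phi$ with an operator on $K$. Up to sign, it sends $y\zeta^{q\beta+(q-1,\dots,q-1)}$ to $\Phi(y)\zeta^\beta$, and it kills the terms $y\zeta^{\beta'}$ which are not of this form. Hence
\begin{equation}\label{eq:stable}
\Phi\bigl(\Lambda(qG+(1-q)K_X,\ qi+\ell(q-1))\bigr)\subseteq\Lambda(G,i).
\end{equation}

\emph{Step 4: Iteration.}
Take $e\gg0$. Put $a=\lfloor\epsilon q/j\rfloor$ and $G_q=(1-q)K_X-ajL$. By \eqref{eq:t0} we have $a(t_0\nu-1)\geq(n+1)q$. So \eqref{eq:s} gives
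\begin{equation}\label{eq:sa}
s^aH^0(X,G_q)\subseteq\Lambda\bigl((1-q)K_X,\ q+\ell(q-1)\bigr).
\end{equation}
Let $\mathcal S$ be the fractional ideal on $F'$ generated by the left side.

We claim that $\Phi(\mathcal S)\supseteq\sO_{F'}$. Write $q-1=rq'+q_0$ with $0\leq q_0<r$. Then $G_q\geq(q'-aj)L-q_0K_X$. For $e\gg0$ the sheaf of the latter divisor is globally generated, since $q'-aj\to\infty$. So $\mathcal S$ contains $\sO_{F'}(q'L-a\Div s-\Gamma)$ for a divisor $\Gamma$ independent of $e$.

Write $\omega=v\eta$, where $\eta$ is a local generator of $\omega_W$. Then $\Phi(y)=\Tr^e(yv^{1-q}\eta)/\eta$, and $\Div v=\pi^*(K_X+B)-B'$. By (T1),
\[\Phi(\mathcal S)\supseteq\tau\bigl(B'_{\geq0}+\tfrac\epsilon j\Div s\bigr),\]
where $B'_{\geq0}$ is the positive part of $B'$. By $(*)$, the divisor $\frac\epsilon j\Div s$ has multiplicity at most $1/(2r)$ at every point of $F'$. The claim now follows from (T4).

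Keep $e$ fixed, and choose a sufficiently ample divisor $H$ on $F'$. Put $U=H^0(F',H)$. By Serre's theorems, $H^0(F',\mathcal S(qH))$ is spanned by $s^aH^0(X,G_q)\cdot U^q$, and its image under $\Phi$ contains $U$. Here $U^q$ denotes the span of the $q$-fold products of elements of $U$.

Choose a Weil divisor $G$ on $X$ with $U\subseteq\Lambda(G,0)$. If $U\subseteq\Lambda(G,i)$, then \eqref{eq:sa} and \eqref{eq:stable} give
\[U\subseteq\Phi\bigl(\Lambda(qG+(1-q)K_X,\ q(i+1)+\ell(q-1))\bigr)\subseteq\Lambda(G,i+1).\]
So $0\neq U\subseteq\Lambda(G,i)$ for every $i$. This contradiction shows that $Z$ is a point.
\end{proof}

\section{Corollaries}\label{sec:cor}

\begin{proof}[Proof of Corollary \ref{cor:wild}]
By Theorem \ref{thm:mfs}, the general fibers occur in finitely many Hilbert schemes. The multiplicity is at most the degree, and the numbers $h^i(\sO)$ are bounded on each Hilbert scheme by semicontinuity.
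\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:finite}]
The base change of $X$ to $\overline{\mathbb F}_q$ is klt. By Theorem \ref{thm:batyrev}, a fixed multiple of $-rK_X$ embeds $X$ over $\mathbb F_q$ in a fixed projective space, with one of finitely many Hilbert polynomials. The corresponding Hilbert schemes have finitely many $\mathbb F_q$-points.
\end{proof}

\end{document}
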